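\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{keylemma}{Key Lemma}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\title{Thick tubes in small balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We show that in every dimension, an arbitrarily small
ball contains a tube of 2-thickness 1. This answers a question of Guth.
\end{abstract}

\maketitle

The $k$-dilation $\Dil_k(F)$ of a smooth map $F$ is the supremum of
$|\Lambda^k dF|$, the largest factor by which $F$ stretches
$k$-dimensional volume. An embedding between manifolds of the same
dimension is $k$-expanding if its inverse has $k$-dilation at most 1.
Following Guth \cite{G2}, a tube of $k$-thickness 1 is a $k$-expanding
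embedding of $S^1(\delta) \times B^{m-1}(1)$ into $\mathbb{R}^m$, for some
$\delta > 0$. Our first theorem determines when such a tube fits inside an
arbitrarily small ball. It allows a sphere of any dimension in place of
the circle.

\begin{theorem} Suppose that $1 \le p \le m-1$ and $2 \le k \le m$. For
every $\epsilon > 0$, there is a number $\delta > 0$ and a smooth
$k$-expanding embedding
$$ S^p(\delta) \times B^{m-p}(1) \rightarrow B^m(\epsilon). $$
If $k = 1$ and $\epsilon < 1$, there is no such embedding for any $\delta$.
\end{theorem}

We deduce Theorem 1 from a statement about the unit sphere
$S^m \subset \mathbb{R}^{m+1}$.

\begin{theorem} Suppose that $1 \le d \le m-1$, and let
$\pi: S^m \rightarrow \mathbb{R}^d$ be the projection to the first $d$
coordinates. For every $\epsilon > 0$, there is a diffeomorphism $G$ of
$S^m$ with
$$ \Dil_2(\pi \circ G) < \epsilon. $$
\end{theorem}

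For $p=1$, the embeddings in Theorem 1 were known when $k > m/2$. The case
$m=3$, $k=2$ goes back to Zel'dovich (see \cite{A}), and Guth extended it
to higher dimensions in \cite{G2}. In Section 13 of that paper, he asks
whether the condition $k > m/2$ is sharp, and whether small balls contain
tubes of 2-thickness 1 in every dimension. The first open case was $m=4$,
$k=2$. Theorem 1 answers both questions.

The same section of \cite{G2} asks what the inequality
$\Lambda^k g \le \Lambda^k g_0$ says about the Uryson widths of a metric
$g$ on $S^m$. Here $g_0$ is the unit round metric. The Uryson width $UW_q$
is the infimum, over continuous maps to $q$-dimensional polyhedra, of the
largest diameter of a fiber.

\begin{cor} For every $m \ge 2$, there are metrics $g$ on $S^m$ with
$\Lambda^k g \le \Lambda^k g_0$ for all $k \ge 2$, and with
$UW_{m-2}(S^m, g)$ arbitrarily large.
\end{cor}

These metrics have bounded volume, so $UW_{m-1}$ is bounded by the
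width-volume estimate of \cite{G3}. Therefore, for $2 \le k \le m$, the
inequality $\Lambda^k g \le \Lambda^k g_0$ bounds $UW_q$ exactly when
$q \ge m-1$.

\vskip5pt

{\bf Overview of thick tubes}

\vskip5pt

First we explain where the condition $k > m/2$ comes from. Take a planar
annulus with radii $s$ and $2s$, and multiply it by an $(m-2)$-dimensional
cube of large side length $\ell$. This tube has $k$-thickness about 1 when
$s \ell^{k-1} = 1$. Its volume is then about
$s^2 \ell^{m-2} = \ell^{m-2k}$. If $k > m/2$, the volume is small, and the
tube can be folded into a small ball. If $k \le m/2$, it is too big.

There are real restrictions on thick tubes in a small ball. In dimension
three they must be unlinked and unknotted, by work of Gehring and of
Freedman and He. (See \cite{FH} and Section 1.1 of \cite{G2}.) In higher
dimensions, Guth proved that they must be untwisted if $k \le (m+1)/2$.
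Theorem 1 shows that for $k \ge 2$, nothing prevents the existence of an
untwisted tube. The number $\delta$ has to be small, since comparing
volumes gives $\delta^p \le C(m) \epsilon^m$. Our proof does not determine
the best $\delta$.

\vskip5pt

{\bf The stalk construction}

\vskip5pt

Think of $S^m$ as the boundary of a neighborhood of
$K \times \{0\} \subset \mathbb{R}^d \times \mathbb{R}^{m+1-d}$, where $K$
is a cubical complex. We grow $K$ from a point to a cube, adding two cells
at a time. At each step we reparametrize the boundary so that its map to
$\mathbb{R}^d$ still has small 2-dilation. The map is a degenerate version
of the projection, which collapses many thin slabs. We argue by induction
on the rank $j$ of this map near the new cells.

If $j \le 1$, the step is free, because a map of rank 1 has 2-dilation
zero however we parametrize it. If $j \ge 2$, we cut the $j$ relevant
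directions into cubes of a small side length $r$, separated by collapsed
slabs. We add these $r^{-j}$ cubes first, each at the end of a thin stalk.
Along a stalk the map has rank at most 1. Near its end the map has bounded
derivative, and we can make the 2-dilation small there by magnifying a
neighborhood of width about $r$.

Magnifying costs almost nothing as long as the neighborhoods are much more
than $r$ apart. We have $j-1$ directions in $\mathbb{R}^d$ in which to
spread the stalks, and at least two more in $\mathbb{R}^{m+1-d}$. In $j+1$
dimensions there is room for $r^{-j}$ points at mutual distance about
$r^{j/(j+1)}$, which is much larger than $r$. This is where we use the
hypothesis $d \le m-1$. Once the cubes are in place, it remains to fill
the slabs between them. There the rank is at most $j-1$, and we use
induction.

Some of these ingredients are familiar. Guth \cite{G2} collapses most of
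the target onto a skeleton in the proof of his h-principle. He also joins
many tiny maps by maps of rank 1 to build a surjection with small
2-dilation, in the spirit of Kaufman's example \cite{K}. Growing a complex
two cells at a time is Whitehead's idea \cite{W}. The new step is the
induction on the rank by means of separated stalks, which can be carried
out entirely with diffeomorphisms.

\vskip5pt

Section 1 associates a smooth hypersurface to a cubical complex, and
Section 2 describes how it changes when the complex grows. Section 3
proves the magnification lemma. Section 4 carries out the induction,
except for a Key Lemma about stalks, which is proved in Section 5.
Section 6 deduces the theorems and the corollary.

\section{Grids and weights}

We use two facts from linear algebra. If a linear map $A$ has singular
values $s_1 \ge s_2 \ge \dots$, then $|\Lambda^k A| = s_1 \cdots s_k$.
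Hence $\Dil_2(F) \le 1$ implies $\Dil_k(F) \le 1$ for all $k \ge 2$. (See
the first appendix of \cite{G1}.) Also, if $A$ has rank at most 1, then
the second singular value of $A+B$ is at most $|B|$, and so
\begin{equation} \label{rankone}
|\Lambda^2 (A+B)| \le (|A| + |B|) |B|.
\end{equation}

Fix a smooth function $\theta$ which equals 1 on $(-\infty, 0]$, equals 0
on $[1, \infty)$, has negative derivative on $(0,1)$, and obeys
$\theta(1-x) = 1 - \theta(x)$. For an interval $R = [a,b]$, let
$\theta_R(x) = \theta( \frac{x-a}{b-a} )$.

A \emph{grid} on the line is a list of an even number of disjoint closed
intervals $R_0 < R_1 < \dots$, called \emph{ramps}. The closed intervals
between consecutive ramps are called \emph{cores}. We label the cores in
order by the vertices and edges of a path, beginning and ending with a
vertex. If the core of a cell $\sigma$ lies between $R_{i-1}$ and $R_i$,
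we set
$$ b_\sigma = \theta_{R_i} - \theta_{R_{i-1}}. $$
This function equals 1 on the core of $\sigma$, and is supported on the
core and the two adjacent ramps.

A grid on $\mathbb{R}^D$ consists of one grid for each coordinate. The
product of the $D$ paths is a cubical complex. For a cell
$\sigma = \sigma_1 \times \dots \times \sigma_D$, we set
$b_\sigma(x) = \prod b_{\sigma_i}(x_i)$. Note that
$\nabla b_\sigma \ne 0$ wherever $0 < b_\sigma < 1$. For a subcomplex $L$,
we define
$$ \rho_L = \sum_{\sigma \in L} b_\sigma, \qquad
W(L) = \{ \rho_L \ge 1/2 \}, \qquad \Sigma(L) = \{ \rho_L = 1/2 \}. $$
We say that a coordinate $x_i$ is \emph{in transition} if it lies in the
interior of a ramp.

\begin{lemma} \label{regular} If $x_i$ is not in transition, then
$\partial_i \rho_L(x) = 0$. If $x_i$ is in transition, then $\rho_L$ is
non-decreasing as $x_i$ moves toward the adjacent vertex core. If
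$0 < \rho_L(x) < 1$, then $\nabla \rho_L(x) \ne 0$.
\end{lemma}

\proof The first claim holds for each $b_\sigma$. For the others, regard
the two unbounded intervals outside each grid as cores of edges which
never occur in $L$. The cells with $b_\sigma(x) > 0$ are obtained by
choosing the adjacent vertex or the adjacent edge in each coordinate in
transition. Then $\rho_L(x)$ is the probability that independent random
choices, with probabilities $b_{\sigma_i}(x_i)$, produce a cell of $L$.
Replacing an edge by the vertex keeps a cell in $L$, which gives the
second claim. If $\nabla \rho_L(x) = 0$, then no such replacement changes
whether a cell belongs to $L$. In that case $\rho_L(x)$ is 0 or 1.
\endproof

In particular, $\Sigma(L)$ is a smooth closed hypersurface.

We can \emph{refine} a grid by inserting an even number of new ramps in
the interior of the core of a vertex $v$. This replaces $v$ by a path, and
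$b_v$ is the sum of the functions of the cells of that path. Each
subcomplex $L$ becomes a subcomplex of the refined grid with the same
function $\rho_L$. We still call it $L$.

A \emph{marked grid} is a grid in which some vertices of each of the $D$
paths are marked. The \emph{rank} of a cell is the number of its factors
which are marked vertices. A \emph{weight} $w$ is a list of smooth
functions $w_i \ge 0$ on the line, where $w_i$ is supported in the
interiors of the cores of the marked vertices of the $i$th path. It
defines a map
$$ \phi_w(x) = \Big( \int^{x_1} w_1, \dots, \int^{x_D} w_D \Big), $$
up to a translation. A coordinate in transition lies outside the support
of its weight. On $\supp b_\sigma$, the rank of $d\phi_w$ is at most the
rank of $\sigma$.

If $D = m+1$ and $\Sigma(L)$ is diffeomorphic to $S^m$, we define
$$ \Delta(L, w) = \inf \{ \Dil_2(\phi_w \circ G) :
G: S^m \rightarrow \Sigma(L) \textrm{ is a diffeomorphism} \}. $$
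Decreasing the weight does not increase $\Dil_2(\phi_w \circ G)$, because
it multiplies the derivative on the left by a diagonal matrix with entries
in $[0,1]$.

The next lemma is the usual flow argument for moving a level set, with the
flow kept tangent to the fibers of $\phi_w$.

\begin{lemma} \label{flow} Let $\rho_t$, $0 \le t \le 1$, be a smooth
family of functions on $\mathbb{R}^D$, independent of $t$ outside a
compact set $X$. Suppose that whenever $\rho_t(x) = 1/2$, there is an
index $i$ with $\partial_i \rho_t(x) \ne 0$ and $x_i \notin \supp w_i$.
Then there is a diffeomorphism $\Theta$ of $\mathbb{R}^D$, equal to the
identity outside $X$, which takes $\{ \rho_0 \ge 1/2 \}$ onto
$\{ \rho_1 \ge 1/2 \}$ and obeys $\phi_w \circ \Theta = \phi_w$.
\end{lemma}

\proof Near each point $(x,t)$ of the level set, use the vector field
$-(\partial_t \rho_t / \partial_i \rho_t) \partial_i$. Away from the level
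set, use zero. Patching with a partition of unity, we get a field $V_t$
which vanishes outside $X$ and obeys $d\phi_w(V_t) = 0$. On the level set,
$\partial_t \rho_t + V_t \rho_t = 0$. Let $\Theta$ be the flow of $V_t$
from time 0 to time 1. \endproof

\section{Expansions}

A subcomplex $L'$ is an \emph{expansion} of a subcomplex $L$ if it
consists of $L$ and exactly two more cells $\sigma$ and $\tau$, with
$\sigma$ a face of $\tau$ of codimension 1. There is one coordinate $u$ in
which $\sigma$ and $\tau$ differ. We call it the direction of the
expansion, and we write
$$ \tau = \alpha \times e, \qquad \sigma = \alpha \times v_+, $$
where $e$ is an edge with endpoints $v_-$ and $v_+$. The \emph{rank} of
the expansion is the rank of $\sigma$. The expansion is \emph{neutral} if
$v_+$ is unmarked. We say that $L$ \emph{expands to} $L''$ if they are
joined by a finite sequence of expansions.

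\begin{lemma} \label{expansion} If $L'$ is an expansion of $L$, there is a
diffeomorphism $\Theta$ of $\mathbb{R}^D$ which takes $W(L)$ onto $W(L')$
and equals the identity outside $\supp (b_\sigma + b_\tau)$. If the
expansion is neutral, we can arrange that $\phi_w \circ \Theta = \phi_w$.
\end{lemma}

\proof After a reflection, $v_-$ lies to the left of $v_+$. Let $R_-$ be
the ramp between $v_-$ and $e$, and let $R_+$ be the ramp to the right of
$v_+$. Write $\theta_\pm = \theta_{R_\pm}$ and $x = (x', u)$. Then
$$ \rho_{L'} - \rho_L = b_\sigma + b_\tau =
b_\alpha(x') (\theta_+(u) - \theta_-(u)). $$
Let $R_t$ be the interval whose endpoints move linearly from those of
$R_-$ to those of $R_+$, and set
$$ \rho_t = \rho_L + b_\alpha(x') (\theta_{R_t}(u) - \theta_-(u)). $$
Since $\theta_- \le \theta_{R_t} \le \theta_+$, we have
$\rho_L \le \rho_t \le \rho_{L'}$.

Suppose that $\rho_t(x) = 1/2$. If $\rho_t(x)$ equals $\rho_L(x)$ or
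$\rho_{L'}(x)$, then the two functions also have the same gradient at $x$,
because their difference has an extremum there. By Lemma \ref{regular},
$\rho_t$ has a non-zero derivative in a coordinate in transition.

Otherwise, $\rho_t = (1-\lambda) \rho_L + \lambda \rho_{L'}$ on the
hyperplane through $x$ where $u$ is constant, for a constant
$0 < \lambda < 1$. If $\rho_t$ has a non-zero derivative in one of the
coordinates $x'$, then that coordinate is in transition. Suppose it has
none. By Lemma \ref{regular}, the derivatives of $\rho_L$ and $\rho_{L'}$
cannot have opposite signs, so all their $x'$-derivatives vanish at $x$.
Subtracting, we get $\nabla b_\alpha(x') = 0$, and so $b_\alpha(x') = 1$.
Now $L$ contains $\alpha \times v_-$. It does not contain $\sigma$, or any
cell with $\sigma$ as a face. Hence $\rho_L(x', \cdot) = \theta_-$ on the
open interval where $\theta_- < \theta_+$, and this interval contains $u$.
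On it, $\rho_t(x', \cdot) = \theta_{R_t}$, and so
$\partial_u \rho_t(x) \ne 0$. If $v_+$ is unmarked, the interval misses
the support of the weight.

Now apply Lemma \ref{flow}, with the weight $w$ if the expansion is
neutral and with the zero weight otherwise. \endproof

\begin{lemma} \label{free} Suppose that $\Sigma(L)$ is diffeomorphic to
$S^m$. If $L'$ is an expansion of $L$ which is neutral or has rank at most
1, then $\Delta(L', w) \le \Delta(L, w)$.
\end{lemma}

\proof Replace each parametrization $G$ by $\Theta \circ G$. In the
neutral case, $\phi_w \circ G$ does not change. In the other case, it
changes only at points sent to $\supp(b_\sigma + b_\tau)$. This set is
preserved by $\Theta$, and $d\phi_w$ has rank at most 1 on it. \endproof

We will build sequences of expansions from two rules. First, if
$X \cap L$ expands to $X$, then $L$ expands to $L \cup X$ by adding the
same cells. Second, if $X_0$ expands to $X$, and $Y_0 \subset Y$ are any
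complexes, then
\begin{equation} \label{product}
(X_0 \times Y) \cup (X \times Y_0) \textrm{ expands to } X \times Y,
\end{equation}
using only directions of $X$. To see this, take the cells of $Y$ outside
$Y_0$ in order of increasing dimension, and multiply the whole sequence
from $X_0$ to $X$ by each one in turn. In particular, any vertex of a
product of paths expands to the whole product.

\section{The magnification lemma}

In this section, distances in $\mathbb{R}^s$ are measured in the maximum
norm.

\begin{lemma} \label{magnify} Let $\Sigma$ be a closed Riemannian
manifold. Suppose that an open subset of $\Sigma$ is identified with
$V \times \Gamma$, where $V \subset \mathbb{R}^s$ is open and $\Gamma$ is
a closed manifold. Let $\Pi$ be the projection to $V$, and let
$V_0 \subset V$ be compact. For each $\beta > 0$, there are constants
$M$ and $r_0 > 0$ with the following property.

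If $r < r_0$, and $\mathcal{P} \subset V_0$ is a set of points at mutual
distance at least $Mr$, then there is a diffeomorphism $\mu$ of $\Sigma$
such that

1. $\mu$ is $(1+\beta)$-Lipschitz.

2. $|d(\Pi \circ \mu)| \le \beta$ at each point $x$ for which
$\Pi(\mu(x))$ is defined and lies within $2r$ of $\mathcal{P}$.
\end{lemma}

\proof The fibers $\Gamma_y = \Pi^{-1}(y)$, $y \in V_0$, form a compact
family of closed submanifolds. Their normal exponential maps therefore
give tubular neighborhoods of a uniform radius. Choose $A \ge 1$ so that
$|d\Pi| \le A$ on these neighborhoods, and so that for small $r$ every
point with $|\Pi - y| \le 2r$ lies within $Ar$ of $\Gamma_y$.

Let $\beta_0 = \min(1/2, \beta/(4A))$. For a sufficiently large $T$, there
is a smooth function $\omega$ on $[0, \infty)$ with
$$ \omega(t) = \beta_0 t \textrm{ for } t \le A/\beta_0, \qquad
\omega(t) = t \textrm{ for } t \ge T, \qquad
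0 < \omega' \le 1 + \beta/2. $$
In the $Tr$-neighborhood of $\Gamma_y$, for $y \in \mathcal{P}$, define
$$ \mu(\exp \xi) = \exp \Big( r \, \omega(|\xi|/r) \frac{\xi}{|\xi|} \Big) $$
for normal vectors $\xi$. Elsewhere let $\mu$ be the identity. If
$M > 2AT$, these neighborhoods are disjoint, and $\mu$ is a
diffeomorphism.

The normal connection splits the tangent spaces of the normal bundle into
horizontal and vertical parts. Give the bundle the metric in which these
parts are orthogonal and carry the metrics of the base and the fiber. On
our neighborhoods, this metric agrees with that of $\Sigma$ up to a factor
$1 + O(r)$, uniformly in $y$. The derivative of $\mu$ preserves the
splitting. It is an isometry on horizontal vectors, and it stretches
vertical vectors by at most $1 + \beta/2$. This gives the first property
for small $r$.

At a point as in the second property, $\mu(x)$ lies within $Ar$ of some
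$\Gamma_y$ with $y \in \mathcal{P}$. So $d\mu$ multiplies vertical vectors
by $\beta_0$. Also, $d\Pi$ vanishes on horizontal vectors along
$\Gamma_y$, so it is $O(r)$ on horizontal unit vectors at $\mu(x)$.
Therefore $|d(\Pi \circ \mu)| \le A \beta_0 + O(r)$, which is at most
$\beta$ for small $r$. \endproof

\section{Induction on the rank}

Fix $d \le m-1$. In each of the last $m+1-d$ coordinates of
$\mathbb{R}^{m+1}$, take a grid with a single unmarked vertex, with $0$ in
the interior of its core. Let $o$ be the product of these vertices. If $K$
is a subcomplex of a marked grid on $\mathbb{R}^d$, we write
$K^+ = K \times o$. The weights in the last coordinates are zero, so we
regard $\phi_w$ as a map to $\mathbb{R}^d$.

\begin{prop} \label{main} Suppose that $\Sigma(K^+)$ is diffeomorphic to
$S^m$, and that $K$ expands to $K'$. For any weight $w$ and any
$\eta > 0$, there is a weight $\tilde w \le w$ such that
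$$ \int \tilde w_i \ge \int w_i - \eta \textrm{ for every } i, \qquad
\Delta((K')^+, \tilde w) \le \Delta(K^+, w) + \eta. $$
\end{prop}

We prove the proposition by induction on the largest rank $j$ of an
expansion in the sequence, for all marked grids at once. By dividing
$\eta$ among the steps, it suffices to treat a single expansion. By Lemma
\ref{free}, we may assume that it has rank $j \ge 2$ and is not neutral.
Let $L = K^+$, and let $\sigma$ and $\tau$ be the cells added to $L$. We
keep the notation $v_\pm$, $e$, $\theta_-$ from Section 2.

\vskip5pt

{\bf Refining the grid}

\vskip5pt

Sort the coordinates of $\mathbb{R}^{m+1}$ into four groups, according to
the factors of $\sigma$.

1. The direction $u$ of the expansion, where the factor is the marked
vertex $v_+$.

2. The other coordinates $q = (q_1, \dots, q_n)$ where the factor is a
marked vertex. Here $n = j-1$.

3. The coordinates $z = (z_1, \dots, z_l)$ where the factor is an unmarked
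vertex. Here $l \ge m+1-d \ge 2$.

4. The coordinates $c$ where the factor is an edge. Let $Q$ be the closed
cube which is the product of these edges, and let $b_Q$ be the function of
its top cell. If there are no such coordinates, $Q$ is a point and
$b_Q = 1$.

We may make an affine change in each coordinate, transforming the weights
so that $\phi_w$ changes only by an isometry of its target. So we assume
that $v_-$ lies to the left of $v_+$. We also assume that in each of the
coordinates $q, u, z$, the core of the vertex of $\sigma$ contains
$[-1,2]$ in its interior, and that on this core the weight is supported in
$(0,1)$.

Choose $0 < \gamma < 1/2$ with $3 \gamma \int w_i < \eta/2$ for all $i$.
Fix four disjoint closed intervals $R_1 < R_2 < R_3 < R_4$ in
$(0, \gamma)$. Let $N$ be a large integer, and let $r = 1/N$. In each of
the coordinates $q, u, z$, insert the ramps
$$ r(a + R_i), \qquad 0 \le a \le N, \quad 1 \le i \le 4. $$
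Let $s_a$ be the new vertex whose core lies between $r(a + R_2)$ and
$r(a + R_3)$. For $a<N$, let $v_a$ be the next vertex, whose core lies
between $r(a + R_4)$ and $r(a+1+R_1)$. In the coordinates $q$ and $u$, we
mark $v_0, \dots, v_{N-1}$. All other new vertices are unmarked.

Let $\chi: \mathbb{R} \rightarrow [0,1]$ be a smooth function of period 1
which vanishes near $[0, \gamma]$ and has mean at least $1 - 2\gamma$. In
the coordinates $q$ and $u$, multiply $w_i(x_i)$ by $\chi(x_i/r)$ on
$[0,1]$. Leave everything else alone, and call the result $w'$. It is a
weight for the refined grid, and $w' \le w$. If $N$ is large, then
\begin{equation} \label{loss}
\int w'_i \ge \int w_i - \eta/2.
\end{equation}

Let $P$ and $Z$ be the products of the paths which replace the vertices of
$\sigma$ in the coordinates $q$ and $z$. Let $J$ be the path in the
coordinate $u$ made of $v_-$, $e$, and the path replacing $v_+$. Set
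$$ T_0 = P \times v_- \times Z. $$
The refined closure of $\tau$ is $P \times J \times Z \times Q$. It meets
$L$ in the union of $T_0 \times Q$ and
$P \times J \times Z \times \partial Q$. For any complex $T$ between $T_0$
and $P \times J \times Z$, we define
$$ L(T) = L \cup (T \times Q). $$
Thus $L(T_0) = K^+$ and $L(P \times J \times Z) = (K')^+$. An expansion of
$T$ gives an expansion of $L(T)$ of the same rank, and it is neutral if
the original one is.

\vskip5pt

{\bf Adding stalks}

\vskip5pt

For $a \in \{0, \dots, N-1\}^n$, write $s_a$ and $v_a$ for the vertices
$(s_{a_1}, \dots, s_{a_n})$ and $(v_{a_1}, \dots, v_{a_n})$ of $P$. Let
$H_a$ be the path of $n$ edges from $s_a$ to $v_a$ which changes the
coordinates in order. These paths are disjoint. The only cells of rank $j$
in $P \times J$ are the vertices $(v_a, v_h)$, with $0 \le h < N$.

For each pair $(a,h)$, we choose a point
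$\nu(a,h) \in \{0, \dots, N-1\}^l$. We call the choice
\emph{$M$-separated} if the points $(a, \nu(a,h)) \in \mathbb{Z}^{n+l}$,
for different pairs $(a,h)$, are at distance at least $M$ in the maximum
norm.

For a fixed integer $M$, such a choice exists once $N$ is large. There are
at most $M^n N$ values of the pair $(a \bmod M, h)$. Since $l \ge 2$,
there are at least $(N/M)^2$ points of $\{0, \dots, N-1\}^l$ with all
coordinates divisible by $M$. So we can assign a different one of these
points to each value. If two pairs $(a,h)$ and $(a',h')$ receive the same
point, then $h = h'$ and $a \equiv a' \bmod M$. The choice is therefore
$M$-separated.

The \emph{stalk} $S_{a,h}$ is a path in $P \times J \times s_{\nu(a,h)}$.
Its first part runs in the direction $u$ from $(s_a, v_-)$ to
$(s_a, v_h)$. Its second part follows $H_a \times v_h$ to $(v_a, v_h)$.
Let $T_1$ be the union of $T_0$ and all the stalks.

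\begin{keylemma} There is an integer $M \ge 3$ such that for all large $N$
and every $M$-separated choice of stalks,
$$ \Delta(L(T_1), w') \le \Delta(L, w) + \eta/2. $$
\end{keylemma}

We prove this in the next section. Fix $M$, $N$, and the stalks so that
the Key Lemma and (\ref{loss}) both hold.

\vskip5pt

{\bf Filling in between the stalks}

\vskip5pt

Consider the following subcomplex of $P \times J$.
$$ Y = (P \times v_-) \cup \bigcup_a (s_a \times J) \cup
\bigcup_{a,h} (H_a \times v_h). $$
We first expand $T_1$ to $Y \times Z$. For each $a$, extend the first part
of each stalk $S_{a,h}$ along the rest of $J$. Then use (\ref{product}) in
the direction $u$ to add the rest of $s_a \times J \times Z$. All these
cells have rank at most 1. Next, the complex built so far meets
$H_a \times v_h \times Z$ in
$$ (s_a \times v_h \times Z) \cup (H_a \times v_h \times s_{\nu(a,h)}). $$
By (\ref{product}), we can add the rest of $H_a \times v_h \times Z$ using
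only the directions $z$. These expansions are neutral. So Lemma \ref{free}
gives
\begin{equation} \label{middle}
\Delta(L(Y \times Z), w') \le \Delta(L(T_1), w') \le \Delta(L, w) + \eta/2.
\end{equation}

Now we expand $Y$ to $P \times J$. Since $s_a$ expands to $H_a$, rule
(\ref{product}) lets us add the rest of each $H_a \times J$. Since $v_-$
expands to $J$, it then lets us add the rest of $P \times J$. The complex
$Y$ already contains every cell of rank $j$, so all these expansions have
rank at most $j-1$.

For each complex $Y'$ in this sequence, we can undo the refinement of
$L(Y' \times Z)$ in the coordinates $z$. The result is $K(Y')^+$, where
$K(Y')$ is a subcomplex of the grid on $\mathbb{R}^d$ refined in $q$ and
$u$ only. Thus $K(Y)$ expands to $K'$ by expansions of rank at most $j-1$.
Apply the inductive hypothesis to this sequence, with the weight $w'$ and
the error $\eta/2$. Together with (\ref{loss}) and (\ref{middle}), it
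gives the weight $\tilde w$ that we need. This proves Proposition
\ref{main}, apart from the Key Lemma.

\section{Attaching the stalks}

We now prove the Key Lemma. Let $\Sigma = \Sigma(L)$. Choose a
diffeomorphism $G: S^m \rightarrow \Sigma$ with
$$ \Dil_2(\phi_w \circ G) \le \Delta(L,w) + \eta/4, $$
and give $\Sigma$ the metric which makes $G$ an isometry. In this section,
$C$ denotes a constant which may depend on the original grid, $w$, $G$,
and the intervals $R_1, \dots, R_4$. It does not depend on $M$, $N$, or
the choice of stalks.

Write $x = (q,u,z)$. Let $I$ be an open interval running from an interior
point of the core of $v_-$ to the point 2, and let
$U = (-1,2)^n \times I \times (-1,2)^l$. We regard $\theta_-(u)$ as a
function of $x$. On $U$, it equals $\rho_{T_0}$. Where $b_Q > 0$, the
functions of the faces of $Q$ add up to 1. From the description of $L$ in
Section 4, we get
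\begin{equation} \label{local}
\rho_L(x,c) = 1 - b_Q(c) (1 - \theta_-(x))
\qquad \textrm{on } U \times \{ b_Q > 0 \}.
\end{equation}

Let $f_{a,h}(x)$ be the sum of the functions of the cells of $S_{a,h}$
outside $T_0$. Then
\begin{equation} \label{added}
\rho_{L(T_1)} = \rho_L + b_Q \sum_{a,h} f_{a,h}.
\end{equation}
Write $\theta_h^- = \theta_{r(h+R_4)}$, $\theta_h^+ = \theta_{r(h+1+R_1)}$,
and $\nu = \nu(a,h)$. Summing over the two parts of the stalk,
\begin{equation} \label{stalk}
f_{a,h} = b_{s_\nu}(z) \Big[ b_{s_a}(q) (\theta_h^+ - \theta_-)(u)
+ (\rho_{H_a} - b_{s_a})(q) (\theta_h^+ - \theta_h^-)(u) \Big].
\end{equation}
The support of $f_{a,h}$ is a compact subset of $U$, on which $(q,z)$ lies
in the cube $r(a, \nu) + [0, 2r]^{n+l}$. Since $M \ge 3$, these supports
are disjoint.

\begin{lemma} \label{model} There is a diffeomorphism $\Theta$ of
$x$-space which takes $\{ \theta_- \ge 1/2 \}$ onto
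$\{ \theta_- + \sum f_{a,h} \ge 1/2 \}$ and equals the identity outside
the supports of the $f_{a,h}$. At each point $x$ of these supports, at
least one of the following holds.

1. $|d\Theta(x)| \le C$.

2. The weights $w'$ in all the coordinates $q$ vanish at $\Theta(x)$.
\end{lemma}

\proof We compare every stalk with a single model. Let $f$ be the function
(\ref{stalk}) for $N = 1$, where $a$, $h$, and $\nu$ are all zero. Adding
this stalk to $T_0$ is a sequence of expansions. By Lemma \ref{expansion},
there is a diffeomorphism $\Theta_0$, equal to the identity outside
$\supp f$, which takes $\{ \theta_- \ge 1/2 \}$ onto
$\{ \theta_- + f \ge 1/2 \}$. It does not depend on $N$.

Given $(a,h)$ and $N \ge 2$, choose a diffeomorphism $\psi$ of the line
with
$$ \psi(u) = u \textrm{ for } u \le -1, \qquad
\psi(u) = u/r - h \textrm{ for } u \ge rh, \qquad 0 < \psi' \le 1/r. $$
Let $\Psi(q,u,z) = (q/r - a, \psi(u), z/r - \nu)$. The ramp of $\theta_-$
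lies to the left of $-1$, and the ramps of $\theta_h^{\pm}$ lie to the
right of $rh$. So $\theta_- \circ \Psi = \theta_-$, and (\ref{stalk})
gives $f \circ \Psi = f_{a,h}$. We define
$\Theta = \Psi^{-1} \circ \Theta_0 \circ \Psi$ on $\supp f_{a,h}$. This
map preserves $\supp f_{a,h}$, and it has the required effect on
$\{ \theta_- \ge 1/2 \}$.

Suppose that the $u$-coordinate of $\Theta(x)$ is at least $rh$. Then the
derivative of $\Psi^{-1}$ at $\Theta_0(\Psi(x))$ is $r$ times the
identity. Since $|d\Psi| \le 1/r$ everywhere, we get
$|d\Theta(x)| \le \sup |d\Theta_0|$.

Suppose instead that it is less than $rh$. Then the second term of
(\ref{stalk}) vanishes near $\Theta(x)$, so the $q$-coordinates of
$\Theta(x)$ lie in $\supp b_{s_a}$. No factor of $s_a$ is marked, and so
the weights vanish there. \endproof

For $(x,c) \in \Sigma$, define $\hat \Theta(x,c) = (\Theta(x), c)$ if
$b_Q(c) > 0$, and $\hat\Theta(x,c) = (x,c)$ otherwise. By (\ref{local}), a
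point of $\Sigma$ with $x \in U$ has either $b_Q = 0$ or $b_Q \ge 1/2$.
Hence $\hat\Theta$ is smooth on $\Sigma$. It equals the identity outside
the compact set
$$ E = \Big\{ (x,c) \in \Sigma : x \in \bigcup \supp f_{a,h}, \
b_Q(c) \ge 1/2 \Big\}. $$
Let $F = \phi_{w'} \circ \hat\Theta: \Sigma \rightarrow \mathbb{R}^d$.

\begin{lemma} \label{identify} There is a diffeomorphism
$\Phi: \Sigma \rightarrow \Sigma(L(T_1))$ with
$\phi_{w'} \circ \Phi = F$.
\end{lemma}

\proof Let $g_0 = \theta_- \circ \Theta^{-1}$ and
$g_1 = \theta_- + \sum f_{a,h}$. Set
$$ g_t = (1-t) g_0 + t g_1, \qquad
\rho_t = \rho_L + b_Q (g_t - \theta_-). $$
By (\ref{added}), $\rho_1 = \rho_{L(T_1)}$. By (\ref{local}),
$$ \rho_t = 1 - b_Q (1 - g_t) \qquad
\textrm{on } U \times \{ b_Q > 0 \}. $$
Outside this set, $\rho_t$ has the same value and gradient as $\rho_L$.
It follows that $\hat\Theta$ is a diffeomorphism from $\Sigma$ onto
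$\{ \rho_0 = 1/2 \}$. By Lemma \ref{flow}, it suffices to show that
wherever $\rho_t = 1/2$, it has a non-zero derivative in a coordinate in
transition for the refined grid.

Outside $U \times \{ b_Q > 0 \}$, this is Lemma \ref{regular}. Inside, we
have $b_Q (1 - g_t) = 1/2$. If $b_Q < 1$, then $\nabla b_Q \ne 0$, and one
of the coordinates $c$ works. If $b_Q = 1$, then $g_t = 1/2$. On $U$, we
have $g_1 = \rho_{T_1}$. So both $g_0$ and $g_1$ have $1/2$ as a regular
value, and by Lemma \ref{model} they have the same superlevel set. Hence
$g_0 = g_1 = 1/2$ at our point, and $\nabla g_t$ is a positive multiple of
$\nabla g_1$. Now Lemma \ref{regular} applies to $g_1$. \endproof

{\it Proof of the Key Lemma.} Let $\Pi = (q,z)$ and $V = (-1,2)^{n+l}$.
When $(q,z) \in V$, the function $\rho_L$ depends only on $(u,c)$. So this
part of $\Sigma$ is a product $V \times \Gamma$, where $\Gamma$ is a
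closed hypersurface in $(u,c)$-space. Let $0 < \beta < 1$. Apply Lemma
\ref{magnify} with $V_0 = [0,1]^{n+l}$, and increase the resulting $M$ to
an integer at least 3. For large $N$ and an $M$-separated choice of
stalks, take $\mathcal{P}$ to be the set of points $r(a, \nu(a,h))$. We
get a diffeomorphism $\mu$ of $\Sigma$. Note that $\Pi(E)$ lies within
$2r$ of $\mathcal{P}$.

We estimate the 2-dilation of $F \circ \mu$ at a point whose image under
$\mu$ is $(x,c)$. If $(x,c) \notin E$, then $F = \phi_{w'}$ nearby. Since
$w' \le w$, the 2-dilation is at most
$$ (1 + \beta)^2 (\Delta(L,w) + \eta/4). $$

Suppose that $(x,c) \in E$. The weights in the coordinates $z$ and $c$
vanish on $U \times \{ b_Q > 0 \}$. In the second case of Lemma
\ref{model}, only the weight in the coordinate $u$ can be non-zero at
$\hat\Theta(x,c)$. Then $dF$ has rank at most 1, and the 2-dilation is
zero. In the first case, $F$ is locally the restriction of a function of
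$x$ alone, whose derivative at our point is at most $C$. Splitting $x$
into $u$ and $\Pi$, we can write
$$ d(F \circ \mu) = F_u \, d(u \circ \mu) + F_\Pi \, d(\Pi \circ \mu),
\qquad |F_u|, |F_\Pi| \le C. $$
The first term has rank at most 1 and norm at most $C$. The second has
norm at most $C \beta$. By (\ref{rankone}), the 2-dilation is at most
$C\beta$.

The constant $C$ does not depend on $\beta$. So if we choose $\beta$ small
enough at the start, then $\Dil_2(F \circ \mu) \le \Delta(L,w) + \eta/2$.
By Lemma \ref{identify}, $\Phi \circ \mu \circ G$ is the required
parametrization of $\Sigma(L(T_1))$. \qed

\section{Constructing thick tubes}

{\it Proof of Theorem 2.} In each coordinate of $\mathbb{R}^d$, take a
grid with one edge, one marked vertex, and one unmarked vertex. Choose a
weight with integral 3 in each coordinate. Let $K$ be the whole cube, and
let $K_0$ be its vertex of rank 0. The hypersurface $\Sigma(K_0^+)$ is
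transverse to the rays from a point where $\rho_{K_0^+} = 1$, and it meets
each of them once, so it is diffeomorphic to $S^m$. The weights vanish on
it, so its value of $\Delta$ is 0. Since $K_0$ expands to $K$, Proposition
\ref{main} applies. For any $\eta > 0$, we get a weight $w$ and a
diffeomorphism $G_0: S^m \rightarrow \Sigma = \Sigma(K^+)$ with
$$ \int w_i > 2 \textrm{ for } 1 \le i \le d, \qquad
\Dil_2(\phi_w \circ G_0) < \eta. $$
It remains to pass from the degenerate map $\phi_w$ to the projection
$\pi$.

Write points as $(x,z) \in \mathbb{R}^d \times \mathbb{R}^{m+1-d}$. The
hypersurface $\Sigma$ is given by $\rho_K(x) b_o(z) = 1/2$. The left side
is a product of functions of one variable, each of which rises on one
ramp, equals 1 on an interval, and falls on another ramp. For $i \le d$,
this interval contains $\supp w_i$. Translate so that $w_i$ has half of
its integral on each side of 0. For $t \ge 0$, define
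$$ y_t(x) = \Big( \int_0^{x_1} (w_1 + t), \dots,
\int_0^{x_d} (w_d + t) \Big). $$
Then $y_0 = \phi_w$. If $|y_0(x)| \le 1$, then $\rho_K(x) = 1$.

The set $\{ b_o = 1/2 \}$ is a radial graph. So there is a diffeomorphism
$\zeta$ of $\mathbb{R}^{m+1-d}$ which preserves each ray from the origin
and takes this set to the unit sphere. Fix a smooth radial function
$\kappa \ge 0$ on $\mathbb{R}^d$ which is non-increasing along rays,
positive at 0, and supported in the unit ball. Define
$$ Y_t(x,z) = \big( y_t(x), (\kappa(y_t(x)) + t) \zeta(z) \big), \qquad
H_t = Y_t / |Y_t| : \Sigma \rightarrow S^m. $$

For $t > 0$, $Y_t$ is a diffeomorphism of $\mathbb{R}^{m+1}$ fixing the
origin. As $Y_t(x,z)$ moves outward along a ray, every non-zero coordinate
of $(x,z)$ moves away from 0 with positive speed. So $\rho_K b_o$ falls
from 1 to 0, with negative derivative where it equals $1/2$. Therefore
$Y_t(\Sigma)$ meets each ray once and transversally, and $H_t$ is a
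diffeomorphism.

Now let $t = 0$. At a point of $\Sigma$ with $\kappa(y_0) \ne 0$, we have
$\rho_K = 1$, and so $|\zeta(z)| = 1$. Hence
$|Y_0|^2 = |y_0|^2 + \kappa(y_0)^2 > 0$ on $\Sigma$, and
$$ \pi \circ H_0 = \lambda \circ \phi_w, \qquad \textrm{where }
\lambda(y) = \frac{y}{ (|y|^2 + \kappa(y)^2)^{1/2} }. $$
The map $\lambda$ has a Lipschitz constant $C(d)$ which does not depend on
$\eta$. As $t \rightarrow 0$, $H_t$ converges to $H_0$ in $C^1$. So for
small $t > 0$, the diffeomorphism $G = H_t \circ G_0$ obeys
$\Dil_2(\pi \circ G) < C(d)^2 \eta$. Since $\eta$ is arbitrary, we are
done. \qed

\vskip5pt

{\it Proof of Theorem 1.} Let $d = m-p$. By Theorem 2, for any $\eta > 0$
we can choose $G$ so that $f = \pi \circ G$ has 2-dilation less than
$\eta$. Let $X = f^{-1}(B^d(1/2))$, where the ball is closed. Normalizing
the last $p+1$ coordinates of $G$ gives a map $\xi: X \rightarrow S^p$,
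and $(\xi, f)$ is a diffeomorphism from $X$ to $S^p \times B^d(1/2)$.

The set $X$ misses some small disk in $S^m$. By reparametrizing the
distance from the center of this disk, with derivative at most 3, we get a
5-Lipschitz diffeomorphism of $S^m$ which takes a hemisphere onto the
complement of the disk. Inverse stereographic projection is a 2-Lipschitz
diffeomorphism from $B^m(1)$ to this hemisphere. After rescaling, we have
a $(10/\epsilon)$-Lipschitz embedding of $B^m(\epsilon)$ in $S^m$ whose
image contains $X$. Pull $X$, $\xi$, and $f$ back by this embedding. Now
$X \subset B^m(\epsilon)$, and $\Dil_2(2f) \le 400 \eta/\epsilon^2$. We
choose $\eta$ so that this number is less than 1.

Since $X$ is compact, the diffeomorphism
$$ (\delta \xi, 2f): X \rightarrow S^p(\delta) \times B^{m-p}(1) $$
has 2-dilation less than 1 for all small $\delta$. Its inverse is
$k$-expanding for every $k \ge 2$.

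Finally, suppose that we have a 1-expanding embedding, and consider the
image of a point of $S^p(\delta) \times \{0\}$. A shortest segment from
this point to the boundary of the tube lies in the tube. Its preimage
joins $S^p(\delta) \times \{0\}$ to
$S^p(\delta) \times \partial B^{m-p}(1)$, so the segment has length at
least 1. The tube therefore contains a ball of radius 1, and
$\epsilon \ge 1$. \qed

\vskip5pt

{\it Proof of the Corollary.} Let $d = m-1$, and let $R$ be large. By
Theorem 2, we can choose $G$ so that $f = R \, \pi \circ G$ has 2-dilation
less than 1. Let $g = f^* Euc + t g_0$, where $Euc$ is the Euclidean
metric. For small $t > 0$, we have $\Lambda^2 g \le \Lambda^2 g_0$, and so
the same inequality holds for every $k \ge 2$.

The map $f$ is 1-Lipschitz for $g$, and it has a continuous section over
$B^{m-1}(R/2)$. Take any continuous map from $S^m$ to an
$(m-2)$-dimensional polyhedron, and compose it with this section. By the
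Lebesgue covering theorem, the composition identifies two points of the
ball at distance at least $c(m) R$. Their lifts lie in one fiber, and
their distance in $(S^m, g)$ is also at least $c(m) R$. Hence
$UW_{m-2}(S^m, g) \ge c(m) R$. \qed

\end{document}
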